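\documentclass[a4paper,11pt,reqno]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1.2in]{geometry}

\numberwithin{equation}{section}

\newcommand{\BB}{\mathbb B}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fS}{\mathfrak S}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}{Question}

\title{K\"ahler groups with prescribed Dehn function}
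\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every finitely presented group $G$ embeds in the fundamental group of a smooth complex projective surface. This fundamental group can be chosen to be hyperbolic relative to $G$, with Dehn function the superadditive closure of the Dehn function of $G$. It follows that K\"ahler groups have the same isoperimetric spectrum as arbitrary finitely presented groups, and that there is a K\"ahler group with unsolvable word problem.
\end{abstract}

\maketitle

\section{Introduction}

The fundamental groups of compact K\"ahler manifolds are known as \textit{K\"ahler groups}. They include the fundamental groups of smooth complex projective varieties. Hodge theory and harmonic maps impose strong conditions on their cohomology, their linear representations and their actions on trees (see \cite{ABCKT}). Much less is known about their subgroups and about the complexity of their word problem. This paper is concerned with a question of Llosa Isenrich and Tessera \cite{LT}.

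\begin{question}
What are the possible Dehn functions of K\"ahler groups?
\label{qnMain}
\end{question}

It is explained in \cite{LT} that lattices provide K\"ahler groups with linear, quadratic and exponential Dehn function. The main theorem of \cite{LT} shows that this list is incomplete: a K\"ahler group of Dimca, Papadima and Suciu \cite{DPS}, which is neither coherent nor of type $\cF_3$, has Dehn function between $n^3$ and $n^6$. That group is a coabelian subgroup of a product of surface groups. Dehn functions of coabelian subgroups of direct products have been studied further in \cite{KL,ABILM}, and in particular the analogous subgroup of a product of three free groups is now known to have quartic Dehn function \cite{ABILM}. However, we know of no earlier K\"ahler group whose Dehn function has been shown to be $n^{\alpha}$ for some $\alpha>2$, or to be superexponential.

We prove that there are essentially no restrictions. A function $f$ is \textit{superadditive} if $f(m+n)\geq f(m)+f(n)$ for all $m,n$. We write $\overline f$ for the smallest superadditive function bounding $f$ from above, and $\delta_G$ for the Dehn function of $G$.

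\begin{theorem}
For every finitely presented group $G$ there is a smooth complex projective surface whose fundamental group $\Pi$ satisfies:
\begin{enumerate}
\item $\Pi$ contains $G$ as a subgroup and is hyperbolic relative to $G$;
\item $\delta_{\Pi}\asymp \overline{\delta_G}$.
\end{enumerate}
\label{thmMain}
\end{theorem}

Thus a superadditive function is the Dehn function of a K\"ahler group if and only if it is the Dehn function of a finitely presented group. Guba and Sapir \cite{GS} conjecture that every Dehn function is equivalent to a superadditive one. If they are right, Theorem \ref{thmMain} is the complete answer to Question \ref{qnMain}. The following consequences do not depend on their conjecture.

\begin{corollary}
\label{corMain}
\leavevmode
\begin{enumerate}
\item The function $n^\alpha$, $\alpha\geq1$, is the Dehn function of a K\"ahler group if and only if it is the Dehn function of a finitely presented group. In particular, every rational $\alpha\geq 2$ occurs.
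\item There is a K\"ahler group which contains every finitely presented group. Its word problem is unsolvable and its Dehn function has no recursive upper bound.
\item Every superadditive Dehn function $f\succcurlyeq n^2$ is the Dehn function of a K\"ahler group which is not coherent, of type $\cF_2$ and not of type $\cF_3$.
\end{enumerate}
\end{corollary}

Part (1) answers Questions 2 and 3 of \cite{LT}, and part (2) answers Questions 4 and 5. The case $f(n)=n^3$ of part (3) already implies the main theorem of \cite{LT}. It was deduced there that non-positive holomorphic bisectional curvature does not force a quadratic isoperimetric inequality. Combining Theorem \ref{thmMain} with a result of Mohsen \cite{Moh} gives a stronger statement.

\begin{corollary}
The surface in Theorem \ref{thmMain} can be chosen to have a K\"ahler metric of negative holomorphic bisectional curvature. In particular, this curvature condition implies no recursive isoperimetric inequality.
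\label{corCurv}
\end{corollary}

To prove Theorem \ref{thmMain} we encode a presentation in a finite arrangement of complex lines in the complex hyperbolic plane. Generators correspond to meridians, which are given order $5$, and relations are imposed by blowing up intersection points. We then place this arrangement in a deep congruence quotient of the ball. The key step is Proposition \ref{propInject}. It shows that the translates of the arrangement are attached to each other along at most one line at a time, so that the group which we have encoded survives.

Several ingredients come from earlier work. Totally geodesic divisors in arithmetic varieties were used to construct K\"ahler groups by Toledo \cite{Tol}; see \cite{ACT} for arrangements in ball quotients. Orbifold structures along such divisors were used by Eyssidieux and by Hu and Wu to control finite quotients (see \cite{HW} and the references there). Of the constructions that we know, \cite{HW} is the closest to ours, and we take from it the passage from orbifolds to smooth surfaces. Weighted blow-ups of line arrangements go back to Hirzebruch \cite{Hir}, and our congruence argument is modelled on Millson's \cite{Mil}. For \textit{singular} projective surfaces every finitely presented group occurs as a fundamental group; see Kapovich \cite{Kap}.

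\medskip
\noindent \textbf{Structure.} Section \ref{secDehn} collects the facts on Dehn functions and relative hyperbolicity that we use. In Section \ref{secArr} we construct the finite arrangement, and in Section \ref{secBall} the projective surface. We show in Section \ref{secSub} that its fundamental group contains $G$. In Section \ref{secRelHyp} we establish relative hyperbolicity and deduce Theorem \ref{thmMain} and its corollaries. Section \ref{secQuestions} contains some questions.

\section{Dehn functions and relative hyperbolicity}
\label{secDehn}

Fix a finite presentation of a group $G$. The \textit{Dehn function} $\delta_G(n)$ is the least $k$ such that each word of length at most $n$ representing $1\in G$ is freely equal to a product of at most $k$ conjugates of relators and their inverses. We write $f\preccurlyeq g$ if $f(n)\leq Cg(Cn)+Cn$ for some constant $C$, and $f\asymp g$ if $f\preccurlyeq g\preccurlyeq f$. Dehn functions are always considered up to $\asymp$.

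A metric space is \textit{$\delta$-hyperbolic} if any four of its points satisfy
\[
d(x,y)+d(z,w)\leq \max\{d(x,z)+d(y,w),\ d(x,w)+d(y,z)\}+2\delta .
\]
A finitely generated group $\Pi$ is \textit{hyperbolic relative to} infinite subgroups $H_1,\dots,H_k$ if it acts properly and isometrically on a proper hyperbolic geodesic space, the action is cocompact on the complement of an invariant family of disjoint open horoballs, and the $H_i$ are the stabilisers of representatives of the orbits of these horoballs. This is Gromov's definition \cite{Gro}; see \cite{Hru} for its equivalence with the other usual ones. By convention finite subgroups may be added to the list. We will use the following known results.

\begin{theorem}
Let $\Pi$ be hyperbolic relative to finitely presented subgroups $H_1,\dots,H_k$, and let $G$ be a finitely presented group.
\begin{enumerate}
\item If $H_k$ is hyperbolic, then it can be removed from the list. If $H_k$ is hyperbolic relative to a subgroup $J$, then it can be replaced by $J$.
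\item If $f=\max_i\delta_{H_i}$, then $f\preccurlyeq\delta_\Pi\preccurlyeq\overline f$. If $\Pi$ is of type $\cF_n$, then so is every $H_i$.
\item If $k=1$ and $H_1$ is a subgroup of a finitely generated group $A$, then $A\ast_{H_1}\Pi$ is hyperbolic relative to $A$.
\item The group $G\ast\ZZ$ is hyperbolic relative to $G$, and $\delta_{G\ast \ZZ}\asymp\overline{\delta_G}$.
\end{enumerate}
\label{thmKnown}
\end{theorem}
\begin{proof}
Part (1) is contained in \cite[Theorem 2.40]{Osi} and \cite[Corollary 1.14]{DS}. The upper bound in (2) follows from \cite[Theorem 2.40]{Osi}, since the relative Dehn function is linear. The rest of (2) holds because the $H_i$ are quasi-retracts of $\Pi$ \cite[Section 4.3]{DGO}. Part (3) is \cite[Theorem 0.1(2)]{Dah}. A free product is hyperbolic relative to its factors, so the first half of (4) follows from (1). The second half is due to Guba and Sapir \cite{GS}; see also \cite[Section 4.3.A]{Sap}.
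\end{proof}

We also need Gromov's local-to-global principle; a proof is given in \cite[Theorem A.1]{Cou}.

\begin{theorem}
For every $\delta>0$ there is $\sigma>0$ with the following property. A simply connected length space is hyperbolic as soon as all its balls of radius $\sigma$ are $\delta$-hyperbolic.
\label{thmCH}
\end{theorem}

Our construction starts from a presentation of a special form.

\begin{lemma}
For every finitely presented group $G$ there is a group $P$ which is hyperbolic relative to a subgroup isomorphic to $G\ast\ZZ$ and has a presentation
\begin{equation}
P=\Big\langle y_1,\dots,y_m \ \Big|\ y_a^5\ \ (1\leq a\leq m),\quad \prod_{a\in I_j}y_a\ \ (1\leq j\leq k)\Big\rangle
\label{eqnP}
\end{equation}
with the following properties. Every $y_a$ has order exactly $5$ in $P$. Each $I_j\subset\{1,\dots,m\}$ has at least two elements, and $|I_j\cap I_{j'}|\leq 1$ for $j\neq j'$. The products are taken in increasing order of $a$.
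\label{lemP}
\end{lemma}
\begin{proof}
If $g_1,\dots,g_l$ generate $G$, then $G\ast\langle t\rangle$ is generated by the infinite order elements $t,g_1t,\dots,g_lt$. For each of these elements $u$ in turn, amalgamate a new copy of $\langle x,x'\mid x^5,x'^5\rangle$ along $u=xx'$. The group being attached is the $(5,5,\infty)$ triangle group, which is hyperbolic relative to its cusp group $\langle xx'\rangle$. By Theorem \ref{thmKnown}(3) and (1), the resulting group $P$ is hyperbolic relative to $G\ast\ZZ$. It is finitely presented and generated by elements $x_1,\dots,x_e$ of order $5$.

Choose a presentation of $P$ whose relators are the $x_b^5$ and a non-empty finite list of non-empty positive words. These words have length at least two, since $x_b\neq1$. Set $y_b=x_b^{-1}$ for $b\leq e$. Number the letters of the positive words by $e+1,\dots,m$, reading one word after the other. If the letter with number $a$ is $x_b$, introduce a generator $y_a$ and the relator $y_by_a$. Each positive word is now the product of the $y_a$ over an interval, and these intervals are disjoint. The pairs $\{b,a\}$ and the intervals are the required sets $I_j$.
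\end{proof}

We fix $G$, $P$ and the presentation \eqref{eqnP} for the rest of the construction.

\section{Line arrangements in the complex ball}
\label{secArr}

Let $C\subset\CC^2$ be open and convex. A \textit{line} in $C$ is a non-empty intersection of $C$ with an affine complex line, and an \textit{arrangement} is a locally finite set $\cL$ of lines. We write $C\setminus\cL$ for the complement of their union. A point on at least two lines is \textit{singular}. The \textit{Hopf loop} $\zeta_p$ of a singular point $p$ is a small positive circle around $p$ in a complex line through $p$ which is not in $\cL$. A \textit{marking} of $\cL$ is a subset of the set of singular points.

Given a marked arrangement and a connected open set $\Omega\subset C$, let $\pi(\Omega,\cL)$ be the quotient of $\pi_1(\Omega\setminus\cL)$ by the normal closure of
\begin{itemize}
\item the fifth powers of all meridians of lines;
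\item the loops $\zeta_p$ for marked singular points $p\in \Omega$;
\item the loops $\zeta_p^5$ for unmarked singular points $p\in \Omega$.
\end{itemize}
Blow up all singular points in $\Omega$. Assign multiplicity $5$ to the strict transforms of the lines and to the exceptional curves over unmarked points. These curves have normal crossings, so we obtain a complex orbifold $\mathrm{Orb}(\Omega,\cL)$. Since $\zeta_p$ is a meridian of the exceptional curve over $p$, its orbifold fundamental group is $\pi(\Omega,\cL)$. In particular, these groups satisfy van Kampen's theorem.

\begin{lemma}
Let $\cL$ be a finite arrangement in $C$. Let $C'\subset C$ be a non-empty open convex set which meets all lines and contains all singular points. Then $\pi_1(C'\setminus\cL)\to\pi_1(C\setminus\cL)$ is an isomorphism, and so is $\pi(C',\cL)\to\pi(C,\cL)$ for every marking.
\label{lemShrink}
\end{lemma}
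\begin{proof}
Let $\Phi$ run over the singular points, the lines and $C$ itself. Pick $f_\Phi\in\Phi\cap C'$, and let $C_\Phi$ be the complement in $C$ of the lines not containing $\Phi$. Take a smooth partition of unity $(\chi_\Phi)$ subordinate to the open cover $(C_\Phi)$ of $C$, and set $f=\sum\chi_\Phi f_\Phi$. Then $f$ maps each line of $\cL$ into itself and takes values in a compact convex set $Q\subset C'$.

The trajectories of the vector field $f(x)-x$ satisfy $x(t)\in e^{-t}x(0)+(1-e^{-t})Q$. So its flow exists for all $t\geq0$, preserves $C$ and $C'$, and eventually carries any compact subset of $C$ into $C'$. The field is tangent to the lines, so the flow also preserves their complement. This proves the first claim. The second follows, because the two groups are obtained by killing the same conjugacy classes.
\end{proof}

We first define our arrangement in the convex domain $\fS=\{(z,w)\mid \re w>|z|^2\}$. Choose points $c_a=e^{i\theta_a}\in\QQ(i)$ with $-\pi/4<\theta_1<\dots<\theta_m<\pi/4$. For $\kappa,\tau\in(0,\frac12)$ consider the following subsets of the $z$-plane:
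\[
U=\{|z|<1+\kappa\},\quad U_a=\{z\in U\mid\re(\bar c_az)\geq1-\kappa\},\quad \Delta_a=\{|z-c_a/2|^2<1/4+\tau\}.
\]
The closed disc with diameter $[0,c_a]$ meets the unit circle only in $c_a$, and $U_a$ shrinks to $c_a$ as $\kappa\to0$. We can therefore choose first $\kappa$ and then a rational $\tau$ so small that the $\overline{U_a}$ are pairwise disjoint, $\overline{\Delta_a}\subset U$, and $\overline{\Delta_a}\cap\overline{U_b}=\emptyset$ for $a\neq b$. Let $\cA$ consist of the lines
\[
V_a=\{z=c_a\}\quad(1\leq a\leq m),\qquad L_{ja}=\{w=\tau+10ji+\bar c_az\}\quad(1\leq j\leq k,\ a\in I_j).
\]
The part of $L_{ja}$ in $\fS$ is a graph over $\Delta_a$, and on it $\re w<2$ and $|\im w-10j|<2$. Hence the singular points of $\cA$ in $\fS$ are
\begin{itemize}
\item the points $p_j=(0,\tau+10ji)$, where the lines $L_{ja}$ with $a\in I_j$ meet;
\item the double points $q_{ja}=(c_a,1+\tau+10ji)$, where $V_a$ meets $L_{ja}$.
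\end{itemize}

\begin{lemma}
There are positive meridians $s_a$ of $V_a$ and $t_{ja}$ of $L_{ja}$ such that, with $\zeta_j=\prod_{a\in I_j}t_{ja}$,
\[
\pi_1(\fS\setminus\cA)=\big\langle s_a,\ t_{ja}\ \big|\ [s_a,t_{ja}],\ [\zeta_j,t_{ja}]\quad(1\leq j\leq k,\ a\in I_j)\big\rangle .
\]
The Hopf loops of $p_j$ and $q_{ja}$ are represented by $\zeta_j$ and $s_at_{ja}$.
\label{lemPres}
\end{lemma}
\begin{proof}
By Lemma \ref{lemShrink} we may replace $\fS$ by $C=\fS\cap\{z\in U\}$. Let $U_0$ be the convex set of all $z\in U$ with $\re(\bar c_az)\leq1-\kappa$ for every $a$. It meets each $U_a$ in a chord. The convex set $U_0\times\{\re w\geq5\}$ lies in $C\setminus\cA$, and we use it as base point. Let $s_a$ be a positive loop around $c_a$ in $U_a\times\{w\}$, starting on the chord, for any $w$ with $\re w\geq5$.

Now let $z\in U_0\cap\Delta_a$ be non-zero with $|\arg z|<\pi/4$. The fibre of $C$ over $z$ is a half-plane, punctured by $L_{ja}$ and possibly by other lines. The point of $L_{jb}$ over $z$ has $\im w=10j+|z|\sin(\arg z-\theta_b)$, which is strictly decreasing in $b$. So the horizontal ray going to the right from the puncture of $L_{ja}$ meets no other puncture. Let $t_{ja}$ be the loop which comes in along this ray, encircles the puncture positively, and returns. Its class is independent of $z$, since $z$ ranges over a convex set. This set contains all small positive real numbers and the point $(1-\kappa)c_a$ of the chord.

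Cut $C$ along the real hyperplanes $\im w=10j+5$, $1\leq j<k$, into slabs $C_1,\dots,C_k$. Cut $C_j$ further into the convex pieces lying over $U_0,U_1,\dots,U_m$.

The piece over $U_0$ meets only the lines $L_{ja}$, $a\in I_j$, and these pass through its interior point $p_j$. By radial deformation their complement in the piece is homotopy equivalent to their complement in $\CC^2$. The fundamental group of the complement of a pencil is generated by a standard system of meridians in a general transversal line. The only relations say that their product, which is the Hopf loop, is central (see e.g. \cite{Ran}). In the fibre over a small $z>0$ the $t_{ja}$ form such a system, and $\zeta_j$ is the loop around all the punctures. So the group of this piece is $\langle t_{ja}\mid[\zeta_j,t_{ja}]\rangle$.

If $a\in I_j$, the piece over $U_a$ meets only $V_a$ and $L_{ja}$, which cross at the interior point $q_{ja}$. Its group is free abelian on $s_a,t_{ja}$, and the Hopf loop is $s_at_{ja}$. It is glued to the piece over $U_0$ along a three-dimensional convex set with one straight line removed, whose group is $\langle t_{ja}\rangle\cong\ZZ$. If $a\notin I_j$, the piece over $U_a$ has group $\langle s_a\rangle\cong\ZZ$ and is glued along a convex set. By van Kampen's theorem,
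\[
\pi_1(C_j\setminus\cA)=\big\langle s_1,\dots,s_m,\ t_{ja}\ \big|\ [s_a,t_{ja}],\ [\zeta_j,t_{ja}]\quad (a\in I_j)\big\rangle .
\]
Finally, $(C_j\cap C_{j+1})\setminus\cA$ is homotopy equivalent to $U\setminus\{c_1,\dots,c_m\}$, so its group is free on $s_1,\dots,s_m$. A second application of van Kampen's theorem finishes the proof.
\end{proof}

For $0<\epsilon<\frac12$ the ellipsoid
\[
\BB=\{(z,w)\mid |z|^2+\epsilon|w|^2+\epsilon<\re w\}
\]
is a complex affine image of the unit ball, and its closure lies in $\fS$. These ellipsoids exhaust $\fS$ as $\epsilon\to0$. We fix $\epsilon$ to be an even power of $\sqrt2-1$, so small that $\BB$ meets all lines of $\cA$ and contains all $p_j$ and $q_{ja}$. From now on we view $\cA$ as an arrangement in $\BB$.

\begin{proposition}
The arrangement $\cA$ has the following properties.
\begin{enumerate}
\item The circles in which its lines meet $\partial\BB$ are pairwise disjoint.
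\item If all singular points are marked, then $\pi(\BB,\cA)\cong P$.
\item If $\cA'\subset\cA$ and no singular point of $\cA'$ is marked, then $\pi(\BB,\cA')$ is hyperbolic.
\end{enumerate}
In the groups in (2) and (3) every meridian of a line has order exactly $5$.
\label{propLocal}
\end{proposition}
\begin{proof}
Part (1) holds because $\partial\BB\subset\fS$ contains no singular point. By Lemma \ref{lemShrink}, Lemma \ref{lemPres} also describes $\pi_1(\BB\setminus\cA)$. Killing the $s_at_{ja}$, the $\zeta_j$ and the fifth powers of the generators gives \eqref{eqnP}, with $t_{ja}=y_a$ and $s_a=y_a^{-1}$. This proves (2), and the meridians have order $5$ by Lemma \ref{lemP}.

For (3), note that $\pi_1(\BB\setminus\cA')$ is obtained from $\pi_1(\BB\setminus\cA)$ by killing the generators of the missing lines. Thus $H=\pi(\BB,\cA')$ is the direct limit of the following system of groups. For each line $\ell\in\cA'$ there is a group $\langle\mu_\ell\rangle\cong\ZZ/5$. For each singular point $p$ of $\cA'$, lying on the suitably ordered lines $\ell_1,\dots,\ell_d$ of $\cA'$, there is a group
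\[
A_p=\big\langle \mu_{\ell_1},\dots,\mu_{\ell_d}\ \big|\ \mu_{\ell_i}^5,\ [\zeta,\mu_{\ell_i}],\ \zeta^5\big\rangle,\qquad \zeta=\mu_{\ell_1}\cdots\mu_{\ell_d}.
\]
Abelianising shows that the $\mu_\ell$ have order $5$ in $H$ and in $A_p$, and that the subgroups $\langle\mu_{\ell_i}\rangle\leq A_p$ intersect pairwise trivially. The quotient of $A_p$ by the finite central subgroup $\langle\zeta\rangle$ is finite if $d=2$ and a cocompact Fuchsian group if $d\geq3$. So $A_p$ is hyperbolic.

Let $\mathcal I$ be the incidence graph of the lines and singular points of $\cA'$. The bipartite graph joining $a$ to $j$ whenever $a\in I_j$ has girth at least $6$. The incidence graph of $\cA$ is obtained from it by replacing each edge by the path $V_a,q_{ja},L_{ja},p_j$. Hence its subgraph $\mathcal I$ has girth at least $18$.

Our system is a simple complex of groups over the cone on $\mathcal I$, with trivial group at the cone point. Make each triangle a hyperbolic triangle with angle $\pi/7$ at the cone point, $\pi/2$ at the line and $\pi/3$ at the singular point. In the local developments, the link of the cone point is $\mathcal I$, and the link of a line is a complete bipartite graph. The link of $p$ is the bipartite graph joining each $g\in A_p$ to the cosets $g\langle\mu_{\ell_i}\rangle$. It has girth at least $6$, because the $\langle\mu_{\ell_i}\rangle$ intersect trivially. So no link contains an embedded loop of length less than $2\pi$.

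By \cite[II.12.28]{BH} the complex of groups is strictly developable, and its development is a CAT($-1$) complex on which $H$ acts cocompactly. Vertex stabilisers are hyperbolic and edge stabilisers are finite. In particular, all inclusions of local groups are quasiconvex, and the action is acylindrical since two distinct points have finite common stabiliser. Martin's combination theorem \cite{Mar} states that under these hypotheses $H$ is hyperbolic.
\end{proof}

\section{Projective surfaces from ball quotients}
\label{secBall}

Equip $\BB$ with the complex hyperbolic metric, with sectional curvatures in $[-4,-1]$. Lines are totally geodesic. Let $o$ be the centre of the ellipsoid and $B_t$ the open metric ball of radius $t$ around $o$. Metric balls are ellipsoids, so they are convex in $\CC^2$. Fix $r$ such that $B_{r-1}$ meets all lines of $\cA$ and contains all its singular points. We will increase $r$ once, in Lemma \ref{lemFlow}, by an amount depending only on $\cA$ and $\BB$. A much larger constant $R>2r$ will be chosen after $r$.

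Let $K=\QQ(\sqrt2,i)$ and $\fo=\ZZ[\sqrt2,i]$. Denote by $x\mapsto x'$ the automorphism of $K$ which fixes $i$ and sends $\sqrt2$ to $-\sqrt2$. The map $x\mapsto(x,x')$ embeds $\fo$ as a lattice in $\CC^2$. Via $(z,w)\mapsto[z:w:1]$, the ball $\BB$ is the set of negative lines of the Hermitian form
\[
h(x,y)=2x_1\bar y_1+2\epsilon x_2\bar y_2+2\epsilon x_3\bar y_3-x_2\bar y_3-x_3\bar y_2 .
\]
This form has coefficients in $\fo$ and signature $(2,1)$. Its conjugate $h'$ is positive definite, since $\epsilon'>1$. In particular, $h$ has no non-zero isotropic vector in $K^3$. For every integer $q\geq3$ the group
\[
\Gamma(q)=\{\gamma\in SU(h,\fo)\mid\gamma\equiv1\bmod q\}
\]
is a torsion-free cocompact lattice in $SU(h)\cong SU(2,1)$ \cite{BHC}. So $\Gamma(q)\backslash\BB$ is a smooth projective surface, by Kodaira's embedding theorem.

\begin{proposition}
For every $R>2r$ there are groups $\Gamma\leq\Lambda$ among the $\Gamma(q)$ such that $\cL=\Gamma\cA$ is locally finite and the following hold:
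\begin{enumerate}[(a)]
\item $d(o,\eta o)>2R$ for all $\eta\in\Lambda\setminus\{1\}$;
\item for $\eta\in\Lambda$, every line of $\cL$ which meets $\eta B_R$ belongs to $\eta\cA$;
\item any two lines of $\cL$ at distance at most $R$ belong to $\eta\cA$ for a common $\eta\in\Lambda$.
\end{enumerate}
\label{propArith}
\end{proposition}
\begin{proof}
We take $\Lambda=\Gamma(q)$ and $\Gamma=\Gamma(qN)$, where $q$ is large and the integer $N$ is specified below, independently of $q$. Property (a) holds for large $q$, because only finitely many elements of $\Gamma(1)$ move $o$ by at most $2R$.

Write each $\ell\in\cA$ as $v_\ell^\perp$, with $v_\ell\in\fo^3$ and $h(v_\ell,v_\ell)>0$. For $t>0$, consider the vectors $v\in\fo^3$ with $h(v,v)=h(v_\ell,v_\ell)$ such that $v^\perp$ meets $B_t$. They form a bounded subset of $\CC^3$, and so do their conjugates, because $h'$ is definite. Hence there are finitely many of them, and $\cL$ is locally finite. For $t=R$ and large $q$, the only one which is congruent to $v_\ell$ modulo $q$ is $v_\ell$. So if $\gamma\in\Gamma$ and $\gamma\ell$ meets $\eta B_R$, then $\eta^{-1}\gamma v_\ell=v_\ell$. This proves (b).

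For (c) we may translate by an element of $\Gamma$. Thus we may assume that the two lines are $u^\perp$ and $(\gamma v)^\perp$, where $u,v$ are among the $v_\ell$ and $\gamma\in\Gamma$. The distance formula for complex lines \cite[Section 3.3]{Gol} gives
\[
|h(u,\gamma v)|^2\leq\cosh^2(R)\,h(u,u)\,h(v,v).
\]
The conjugate $h(u,\gamma v)'$ is bounded independently of $\gamma$ by the Cauchy--Schwarz inequality for $h'$. Since $h(u,\gamma v)-h(u,v)\in q\fo$, for large $q$ we get
\begin{equation}
h(u,\gamma v)=h(u,v).
\label{eqnGram}
\end{equation}
If $u=v$, then \eqref{eqnGram} says that $\gamma v-v$ is isotropic. So $\gamma v=v$, and we can take $\eta=1$.

Suppose that $u\neq v$. For $x,y\in K^3$ define $x\boxtimes y\in K^3$ by $h(\,\cdot\,,x\boxtimes y)=\det(x,y,\,\cdot\,)$. This vector is orthogonal to $x$ and $y$, and it is $\QQ$-linear in each of them. If $x,y$ are independent, then
\[
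d=h(x\boxtimes y,x\boxtimes y)=\det(x,y,x\boxtimes y)
\]
is a non-zero real number. Computing the Gram determinant of $(x,y,x\boxtimes y)$ in two ways shows that $d\cdot\det h$ is the Gram determinant of $(x,y)$.

By \eqref{eqnGram}, the matrices $M=(u,v,u\boxtimes v)$ and $M_\gamma=(u,\gamma v,u\boxtimes\gamma v)$ therefore have the same Gram matrix and the same non-zero determinant. So $\eta=M_\gamma M^{-1}$ lies in $SU(h,K)$, and it satisfies $\eta u=u$ and $\eta v=\gamma v$. Moreover,
\[
\eta-1=(0,\ y,\ u\boxtimes y)\,M^{-1},\qquad\text{where } y=\gamma v-v\in qN\fo^3 .
\]
The right hand side is a $\QQ$-linear function of $y$ which depends only on $u$ and $v$. Choose $N$ such that each of these finitely many functions maps $N\fo^3$ to matrices over $\fo$. Then $\eta\in\Gamma(q)$, and both lines belong to $\eta\cA$.
\end{proof}

For $\eta\in\Lambda$ we call $\cC_\eta=\cL\cap\eta\cA$ the \textit{cluster} of $\eta$. By (b), it is the set of lines of $\cL$ which meet $\eta B_r$, and also the set of those which meet $\eta B_R$. By (a) and (c), every singular point of $\cL$ lies in exactly one ball $\eta B_{r-1}$. We mark it if and only if $\eta\in\Gamma$. This marking is $\Gamma$-invariant. Set
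\[
H_\eta=\pi(\eta B_r,\cL).
\]
If $\eta\in\Gamma$, then $\cC_\eta=\eta\cA$. The other clusters account for unwanted intersections between translates of $\cA$. By Lemma \ref{lemShrink} and Proposition \ref{propLocal},
\begin{equation}
H_\eta\cong P\ \text{ if }\eta\in\Gamma,\qquad H_\eta\text{ is hyperbolic if }\eta\in\Lambda\setminus\Gamma,
\label{eqnH}
\end{equation}
and in both cases the meridians of the lines of $\cC_\eta$ have order $5$ in $H_\eta$.

Let $\cX=\Gamma\backslash\mathrm{Orb}(\BB,\cL)$ and let $\Pi$ be its orbifold fundamental group. There is a short exact sequence
\[
1\to\pi(\BB,\cL)\to\Pi\to\Gamma\to1 .
\]
The next statement is a special case of \cite[Lemma 6]{HW}, where the projective bundle construction is in turn credited to earlier work. We include the argument for completeness.

\begin{lemma}
The group $\Pi$ is the fundamental group of a smooth complex projective surface.
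\label{lemProj}
\end{lemma}
\begin{proof}
The space underlying $\cX$ is a blow-up $X$ of $\Gamma\backslash\BB$ at finitely many points, so it is a smooth projective surface. The orbifold locus is a simple normal crossing divisor $D_1\cup\dots\cup D_l$ with all multiplicities equal to $5$. There are tautological orbifold line bundles $E_j$ on $\cX$ with $E_j^{\otimes5}=\cO(D_j)$, and the local groups act faithfully on the fibres of $\bigoplus E_j$. Let $\mathcal W\to\cX$ be the bundle of lines in $(\cO\oplus\bigoplus E_j)^{\oplus3}$. Its fibres are simply connected, so its orbifold fundamental group is $\Pi$.

Let $W$ be the normal compact complex space underlying $\mathcal W$. Raising the fibre coordinates to the fifth power defines a finite holomorphic map from $W$ to the bundle of lines in $(\cO\oplus\bigoplus\cO(D_j))^{\oplus3}$ over $X$. So $W$ is projective.

A non-trivial element of a local group of $\cX$ has at least two eigenvalues on the fibre of $(\cO\oplus\bigoplus E_j)^{\oplus3}$, each of multiplicity at least three. Hence the locus $\Sigma\subset W$ of points with non-trivial isotropy has codimension at least three. It follows that $W\setminus\Sigma$ is a smooth quasi-projective variety with fundamental group $\Pi$.

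A general hyperplane section of a smooth connected quasi-projective variety of dimension at least three is smooth and connected, and has the same fundamental group \cite[Part II, Section 1.2]{GM}. We cut $W$ down to a surface by general hyperplanes. This surface avoids $\Sigma$, so it is smooth and projective with fundamental group $\Pi$.
\end{proof}

\section{Subgroups defined by clusters}
\label{secSub}

The aim of this section is the following result.

\begin{proposition}
If $R$ is sufficiently large, then $H_\eta\to\pi(\BB,\cL)\leq\Pi$ is injective for every $\eta\in\Lambda$.
\label{propInject}
\end{proposition}

We begin by specifying $R$. Identify $\BB$ with the unit ball by an affine map, so that $o$ is the origin. For a unit vector $e$ and $\beta>0$, the ball is covered by the two convex sets
\[
O_e=\{x\in\BB\mid\re\langle x,e\rangle>1-2\beta\},\qquad O'_e=\{x\in\BB\mid\re\langle x,e\rangle<1-\beta\}.
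\]
By Proposition \ref{propLocal}(1) we can fix $\beta$ so small that every $O_e$ is disjoint from $B_r$ and meets at most one line of $\cA$.

Let $Q_e$ be the union of the metric balls $B(y,d(o,y)+r)$, where $y$ runs over the ray from $o$ to $e$. This is a horoball, and its Euclidean closure meets $\partial\BB$ only in $e$. So $Q_e\setminus B_R$ shrinks to $e$ as $R\to\infty$. A line which misses $B_R$ has Euclidean diameter at most $2/\cosh R$. Therefore, for large $R$,
\begin{equation}
O'_e\text{ is disjoint from }Q_e\setminus B_R\text{ and from every line which meets }Q_e\text{ but not }B_R .
\label{eqnCap}
\end{equation}
By rotational symmetry this condition on $R$ does not depend on $e$. We assume that it holds.

Fix $\eta_0\in\Lambda$ and enumerate $\Lambda=\{\eta_0,\eta_1,\dots\}$ so that $d(\eta_0o,\eta_no)$ is non-decreasing. Write $\cC_n=\cC_{\eta_n}$ and $\cL_n=\cC_0\cup\dots\cup\cC_n$. We mark a singular point of $\cL_n$ if it is marked in $\cL$.

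\begin{lemma}
For each $n\geq1$ there is a unit vector $e$ such that $O=\eta_nO_e$ and $O'=\eta_nO'_e$ satisfy:
\begin{enumerate}
\item $\eta_jB_r\subset O$ for $j<n$; in particular, every line of $\cL_{n-1}$ meets $O$;
\item the lines of $\cL_n$ which meet $O'$ are exactly those of $\cC_n$;
\item at most one line of $\cC_n$ meets $O$, and this line either belongs to $\cL_{n-1}$ or is disjoint from all lines of $\cL_{n-1}$.
\end{enumerate}
\label{lemSplit}
\end{lemma}
\begin{proof}
Let $e$ be the endpoint of the ray from $o$ through $\eta_n^{-1}\eta_0o$. For $j<n$ we have
\[
\eta_jB_r\subset B\big(\eta_0o,\ d(\eta_0o,\eta_no)+r\big)\subset\eta_nQ_e ,
\]
and $\eta_jB_r$ misses $\eta_nB_R$ by Proposition \ref{propArith}(a). By \eqref{eqnCap} it misses $O'$, which gives (1).

Every line of $\cL_{n-1}$ meets some $\eta_jB_r$ with $j<n$, and hence meets $\eta_nQ_e$. If it also meets $O'$, then it meets $\eta_nB_R$ by \eqref{eqnCap}, so it belongs to $\cC_n$. Conversely, all lines of $\cC_n$ meet $\eta_nB_r\subset O'$. This gives (2).

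The first assertion of (3) holds by the choice of $\beta$. Together with (1) it shows that
\begin{equation}
|\cC_j\cap\cL_{j-1}|\leq1\quad\text{for all }j\geq1 .
\label{eqnOne}
\end{equation}
Suppose that $\ell\in\cC_n\setminus\cL_{n-1}$ meets $O$ and intersects some $\ell'\in\cL_{n-1}$. By Proposition \ref{propArith}(c), both lines belong to some $\cC_j$. We cannot have $j<n$, since $\ell\notin\cL_{n-1}$. We cannot have $j=n$, since both lines meet $O$. The remaining case $j>n$ contradicts \eqref{eqnOne}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propInject}]
We show by induction on $n$ that the map $H_{\eta_0}\to\pi(\BB,\cL_n)$ induced by inclusion is injective, and that all meridians of lines have order $5$ in $\pi(\BB,\cL_n)$. For $n=0$ the map is an isomorphism by Lemma \ref{lemShrink}, and both claims hold.

Let $n\geq1$ and take $O,O'$ from Lemma \ref{lemSplit}. The lines of $\cL_n$ which meet $O$ are those of $\cL_{n-1}$ and at most one further line $\ell$, which is disjoint from them. Forgetting $\ell$ defines a homomorphism $\pi(O,\cL_n)\to\pi(\BB,\cL_{n-1})$ which is compatible with the maps from $H_{\eta_0}$. By induction, $H_{\eta_0}$ injects in $\pi(O,\cL_n)$, and the meridians of the lines of $\cL_{n-1}$ have order $5$ there. The same is true for the meridian of $\ell$, because the linking number with $\ell$ defines a homomorphism $\pi(O,\cL_n)\to\ZZ/5$.

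By Lemma \ref{lemSplit}(2), and Lemma \ref{lemShrink} applied to $B_r\subset O'_e$, we have $\pi(O',\cL_n)\cong H_{\eta_n}$. In this group, too, the meridians have order $5$. The set $O\cap O'$ is the $\eta_n$-translate of a convex set, and by Lemma \ref{lemSplit}(2) and (3) it meets at most one line of $\cL_n$. So $J=\pi(O\cap O',\cL_n)$ is either trivial or generated by a meridian of order $5$. In both cases it injects in the groups on either side. Van Kampen's theorem now yields an amalgamated product
\[
\pi(\BB,\cL_n)=\pi(O,\cL_n)\ast_J H_{\eta_n}.
\]
Both factors embed in it, which completes the induction.

Finally, suppose that $g\in H_{\eta_0}$ is trivial in $\pi(\BB,\cL)$. By compactness it is trivial in $\pi(B_t,\cL)$ for some large $t$. Every line of $\cL$ belongs to a cluster, so for large $n$ the marked arrangements $\cL$ and $\cL_n$ agree on $B_t$. Then $g$ is trivial in $\pi(\BB,\cL_n)$, and hence $g=1$.
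\end{proof}

Since $G\leq P\cong H_1$, we have now shown that every finitely presented group embeds in a K\"ahler group.

\section{A cusped space}
\label{secRelHyp}

To determine the Dehn function of $\Pi$ we will prove the following.

\begin{proposition}
If $r$ is sufficiently large and $R$ is sufficiently large in terms of $r$, then $\Pi$ is hyperbolic relative to the subgroups $H_\eta$, where $\eta$ runs over representatives of $\Gamma\backslash\Lambda$.
\label{propRelHyp}
\end{proposition}

We will attach a cusp to each cluster. On balls of radius much smaller than $R$, the universal cover then agrees with one of finitely many model spaces which do not depend on $R$. We first give a criterion for these models to be hyperbolic. It is a version of the usual computation of distances in a horoball.

\begin{lemma}
Let $M=\bigcup_{t\in\RR}F_t\times\{t\}\subset F\times\RR$, where $F_t\subset F_s$ for $s\leq t$, and $F_t=F$ for all sufficiently negative $t$. Assume that each $F_t$ carries a length element $ds_t$, that $ds_{t-u}\leq e^{-u/2}ds_t$ on $F_t$ for $u\geq0$, and that any two points of $F$ are joined by a path of finite length. Then every length metric on $M$ whose length element is within a bounded factor of $|dt|+ds_t$ is hyperbolic.
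\label{lemCrit}
\end{lemma}
\begin{proof}
Hyperbolicity of length spaces is a bi-Lipschitz invariant, so we may assume that the length element is $|dt|+ds_t$. Write $t_x$ for the height of $x\in M$. For $u\leq\min\{t_x,t_y\}$ let $d_u(x,y)\in[0,\infty]$ be the path distance in $(F_u,ds_u)$ between the projections of $x$ and $y$. A path from $x$ to $y$ with lowest height $u$ has vertical length at least $t_x+t_y-2u$ and horizontal length at least $d_u(x,y)$. Conversely, one can go down to height $u$, across, and up again. Thus
\[
d(x,y)=\inf_{u\leq\min\{t_x,t_y\}}\big(t_x+t_y-2u+d_u(x,y)\big).
\]
Let $\mu=\mu(x,y)\in\RR$ be the supremum of the $u\leq\min\{t_x,t_y\}$ with $d_u(x,y)\leq1$. Then $d_u(x,y)\leq1$ for $u<\mu$, and $d_u(x,y)\geq e^{(u-\mu)/2}$ for $u>\mu$. Since $e^{s/2}-2s\geq-2$ for all $s$, we obtain
\begin{equation}
\big|d(x,y)-\big(t_x+t_y-2\mu(x,y)\big)\big|\leq2 .
\label{eqnDist}
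\end{equation}
The triangle inequality for $d_u$ and the estimate $d_{u-2}\leq d_u/2$ give
\[
\mu(x,z)\geq\min\{\mu(x,y),\mu(y,z)\}-2 .
\]
Given four points $x,y,z,w$, we may assume by symmetry that $\mu(x,z)$ is the largest of $\mu(x,z)$, $\mu(x,w)$, $\mu(y,z)$, $\mu(y,w)$. Then $\mu(x,y)\geq\mu(y,z)-2$ and $\mu(z,w)\geq\mu(x,w)-2$. By \eqref{eqnDist}, $d(x,y)+d(z,w)\leq d(x,w)+d(y,z)+16$.
\end{proof}

The radial flow from $o$ need not preserve the lines of $\cA$, but it can be corrected.

\begin{lemma}
If $r$ is large enough, then there is a diffeomorphism $\partial B_r\times[r,\infty)\to\BB\setminus B_r$ which is the identity on $\partial B_r\times\{r\}$ and has the following properties:
\begin{enumerate}
\item it maps $\partial B_r\times\{t\}$ onto $\partial B_t$, and $(\ell\cap\partial B_r)\times[r,\infty)$ onto $\ell\setminus B_r$ for every $\ell\in\cA$;
\item the length elements $ds_t$ induced on the levels satisfy $ds_{t-u}\leq e^{-u/2}ds_t$ for $r\leq t-u\leq t$;
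\item the length element of $\BB$ is within a bounded factor of $|dt|+ds_t$.
\end{enumerate}
\label{lemFlow}
\end{lemma}
\begin{proof}
Let $\rho$ be the distance from $o$. For $\ell\in\cA$, let $\rho_\ell$ be the distance from a chosen point of $\ell$. Then $\nabla\rho_\ell$ is tangent to $\ell$ along $\ell$, and $|\nabla\rho_\ell-\nabla\rho|\to0$ as $\rho\to\infty$, by angle comparison. By Hessian comparison, each $\varphi\in\{\rho,\rho_\ell\}$ has bounded Hessian outside a compact set and satisfies $\mathrm{Hess}\,\varphi(v,v)\geq|v|^2-d\varphi(v)^2$.

Let $\chi_\ell$ be a smooth function of the distance to $\ell$, with values in $[0,1]$, which equals $1$ near $\ell$ and vanishes at distance at least $1$. Its gradient is bounded. By Proposition \ref{propLocal}(1), the supports of the $\chi_\ell$ are disjoint outside a compact set. There the field
\[
\xi_0=\nabla\rho+\sum_{\ell\in\cA}\chi_\ell\,(\nabla\rho_\ell-\nabla\rho)
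\]
is tangent to all lines of $\cA$ and has bounded covariant derivative. Uniformly in unit vectors $v\perp\nabla\rho$, we have
\[
|\xi_0-\nabla\rho|\to0,\qquad\langle\xi_0,v\rangle\to0,\qquad\liminf\,\langle\nabla_v\xi_0,v\rangle\geq1\qquad\text{as }\rho\to\infty .
\]
The function $f=d\rho(\xi_0)$ tends to $1$ and has bounded gradient. The field $\xi=\xi_0/f$ satisfies $d\rho(\xi)=1$ and
\[
\langle\nabla_v\xi,v\rangle=f^{-1}\langle\nabla_v\xi_0,v\rangle-f^{-2}\,df(v)\,\langle\xi_0,v\rangle .
\]
So for large $r$ we have $|\xi|\leq2$ and $\langle\nabla_v\xi,v\rangle\geq\frac12$ outside $B_r$.

The flow of $\xi$ gives a diffeomorphism satisfying (1). A vector $v$ which is tangent to the spheres and transported by the flow satisfies $\frac d{dt}|v|^2=2\langle\nabla_v\xi,v\rangle\geq|v|^2$, which gives (2). For $a\in\RR$ and any $v\perp\nabla\rho$ we have $\frac14(|a|+|v|)\leq|a\xi+v|\leq2(|a|+|v|)$, which gives (3).
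\end{proof}

We fix such an $r$ and describe the models. In what follows, an orbifold cover is identified with its underlying space, and the length of a path in it is the length of its projection.

\subsection*{Models near a cluster}
For each $\cA'\subset\cA$, fix a Riemannian metric $g$ on the blow-up of $\BB$ at the singular points of $\cA'$, equal to the complex hyperbolic metric outside $B_{r-1}$. Give $\cA'$ the empty marking; if $\cA'=\cA$, we also allow the full marking. Let $Z$ be the part of $\mathrm{Orb}(\BB,\cA')$ over $\overline{B_r}$. Let $\widetilde Z$ be its universal orbifold cover, and $\partial\widetilde Z\subset\widetilde Z$ the preimage of $\partial B_r$. By Lemma \ref{lemFlow}(1), the universal cover of $\mathrm{Orb}(\BB,\cA')$ is $\widetilde Z\cup(\partial\widetilde Z\times[r,\infty))$. Attach to it the \textit{cusp} $\widetilde Z\times(-\infty,r]$, with metric $dt^2+e^{2(t-r)}g$, along its \textit{base} $\widetilde Z\times\{r\}$. The resulting space
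\[
\big(\widetilde Z\times(-\infty,r]\big)\cup\big(\partial\widetilde Z\times[r,\infty)\big)
\]
is hyperbolic by Lemmas \ref{lemCrit} and \ref{lemFlow}.

\subsection*{Models away from the clusters}
These are $\BB$ itself and its five-fold cyclic cover branched along a line $\ell$. The latter is independent of $\ell$ up to isometry. It is hyperbolic by Lemma \ref{lemCrit}, applied in horospherical coordinates centred at an ideal point of $\ell$. Indeed, the geodesic flow towards that point preserves $\ell$, and in time $u$ it contracts lengths on horospheres by a factor of at least $e^{u}$.

\medskip
There are finitely many models, and they do not depend on $R$. Choose $\delta>0$ such that all of them are $\delta$-hyperbolic, and let $\sigma$ be given by Theorem \ref{thmCH}.

\begin{proof}[Proof of Proposition \ref{propRelHyp}]
By Proposition \ref{propLocal}(1), the set of points within distance $4\sigma$ of two distinct lines of $\cA$ is bounded. Choose $R>2r+8\sigma$ such that this set lies in $B_{R/2}$ and Proposition \ref{propInject} applies.

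Over each ball $\eta B_r$, use $\eta$ to transport the metric chosen for the subarrangement $\eta^{-1}\cC_\eta$. Elsewhere use the complex hyperbolic metric. This defines a $\Gamma$-invariant Riemannian metric on the blow-up of $\BB$ at the singular points of $\cL$, and hence a length metric on the universal orbifold cover $\widetilde\cX$. The space $\widetilde\cX$ is simply connected, and $\Pi$ acts on it properly and cocompactly.

By Proposition \ref{propInject}, each component of the preimage of $\eta\overline{B_r}$ in $\widetilde\cX$ is a copy of the corresponding space $\widetilde Z$, with stabiliser conjugate to $H_\eta$. Attach a cusp to each such component, for all $\eta\in\Lambda$. We obtain a simply connected proper geodesic space $Y$ with a proper isometric action of $\Pi$.

We claim that each ball $B(x,\sigma)\subset Y$ is isometric to a subset of a model. Its metric is determined by the lengths of paths in $B(x,4\sigma)$. Consider the map $Y\to\BB$ which collapses the cusps onto their bases, projects and blows down. It preserves the lengths of paths lying over the complement of the balls $\eta\overline{B_r}$. Let $\bar x$ be the image of $x$.

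Suppose first that $\bar x\in\eta B_{R/2}$ for some $\eta\in\Lambda$. Over $\eta B_R$ the arrangement $\cL$ agrees with $\cC_\eta$. By Proposition \ref{propInject}, the component of the preimage of $\eta B_R$ which contains $x$ is identified, preserving lengths, with the part $\{t<R\}$ of the model of this cluster. Neither in $Y$ nor in the model can a path of length at most $4\sigma<R/2$ starting at $x$ leave this part. This proves the claim in the first case.

Otherwise $B(\bar x,4\sigma)$ is disjoint from all $\eta\overline{B_r}$. If two distinct lines of $\cL$ met this ball, they would belong to a common $\eta\cA$ by Proposition \ref{propArith}(c). The choice of $R$ would then give $\bar x\in\eta B_{R/2}$. So the ball meets at most one line. By Proposition \ref{propInject}, the meridian of every line has order $5$ in $\Pi$. Hence each component of the preimage of $B(\bar x,4\sigma)$ is either a copy of this ball or its five-fold cyclic cover branched along the line. This proves the claim in the second case.

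By Theorem \ref{thmCH}, $Y$ is hyperbolic. Let $Y'$ be obtained from $Y$ by removing the cusps with finite stabiliser, keeping their bases, and give $Y'$ its length metric. These bases have uniformly bounded diameter and are at distance at least $1$ from each other. So the inclusion $Y'\to Y$ is a quasi-isometric embedding, and $Y'$ is again a proper hyperbolic geodesic space.

In a cusp of $Y'$, the distance between any two vertical rays tends to zero. The Busemann function of a vertical ray starting on the base therefore equals $t-r$ in that cusp, and equals the distance to the base outside it. Thus the cusps without their bases form an invariant family of disjoint open horoballs. Their complement is $\widetilde\cX$, on which $\Pi$ acts cocompactly. Their orbits correspond to the cosets $\Gamma\eta$ with $H_\eta$ infinite, and their stabilisers are the conjugates of these $H_\eta$.
\end{proof}

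\begin{proof}[Proof of Theorem \ref{thmMain}]
Choose $r$ and $R$ as in Proposition \ref{propRelHyp}. By Lemma \ref{lemProj}, $\Pi$ is the fundamental group of a smooth projective surface. By Proposition \ref{propRelHyp}, \eqref{eqnH} and Theorem \ref{thmKnown}(1), it is hyperbolic relative to $P$. By Lemma \ref{lemP} and Theorem \ref{thmKnown}(1) and (4), it is then hyperbolic relative to $G\ast\ZZ$, and also relative to $G$. Applying Theorem \ref{thmKnown}(2) to these two structures gives
\[
\overline{\delta_G}\asymp\delta_{G\ast\ZZ}\preccurlyeq\delta_\Pi\preccurlyeq\overline{\delta_G}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{corMain}]
For (1), note that $n^\alpha$ is superadditive and that K\"ahler groups are finitely presented. Finitely presented groups with Dehn function $n^\alpha$ exist for all rational $\alpha\geq2$ by \cite{BBFS}.

For (2), apply Theorem \ref{thmMain} to Higman's finitely presented group containing all finitely presented groups \cite{Hig}. Then $\Pi$ has a finitely generated subgroup with unsolvable word problem, so its own word problem is unsolvable. A recursive upper bound on $\delta_\Pi$ would solve it.

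For (3), let $G_0$ have Dehn function $f$, and let $S$ be Stallings' group \cite{Sta}. The group $S$ is finitely presented, contains the non-coherent group $F_2\times F_2$, has infinitely generated third homology, and has quadratic Dehn function \cite{DERY}. So $G=G_0\ast S$ is neither coherent nor of type $\cF_3$, and $\delta_G\asymp f$ by Theorem \ref{thmKnown}(2). The group $\Pi$ of Theorem \ref{thmMain} is finitely presented, has Dehn function $f$ and is not coherent. By Theorem \ref{thmKnown}(2) it is not of type $\cF_3$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corCurv}]
Mohsen \cite{Moh} proves that a projective manifold of dimension at least $4d-1$, equipped with a K\"ahler metric, contains smooth $d$-dimensional complete intersections on which the induced metric has negative holomorphic bisectional curvature. Apply this with $d=2$ to the product of the surface in Theorem \ref{thmMain} with $\PP^5$. By the Lefschetz theorem, the resulting surface has fundamental group $\Pi$.
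\end{proof}

\section{Questions}
\label{secQuestions}

All groups constructed here contain elements of order $5$, and we have no control over their residual finiteness. This suggests two refinements of Theorem \ref{thmMain}.

\begin{question}
Does every torsion-free finitely presented group embed in a torsion-free K\"ahler group?
\end{question}

\begin{question}
Which Dehn functions occur for residually finite K\"ahler groups, for linear ones, and for fundamental groups of aspherical compact K\"ahler manifolds?
\end{question}

Since our groups surject onto lattices in $SU(2,1)$, they give no information on the last question of \cite{LT}, which asks whether nilpotent K\"ahler groups satisfy a quadratic isoperimetric inequality.

\end{document}
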